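\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,array}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathbb R}
\newcommand{\NL}{\mathcal N}

\begin{document}
\title[Almost every GIET is Morse--Smale]{Almost every generalized interval exchange transformation is Morse--Smale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a generic finite-dimensional family of generalized interval exchange transformations (GIETs) of class $C^r$, $r\ge2$, and of any genus, Lebesgue almost every map is Morse--Smale. In particular, the combinatorial rotation number is irrational with probability zero. This answers, for the space of all GIETs, a question of S.~Marmi, P.~Moussa and J.-C.~Yoccoz.

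More precisely, we show that in every monotone one-parameter family almost every map is either Morse--Smale, or minimal with zero mean non-linearity. The proof goes through two results that hold in every monotone family: almost no parameter has a wandering interval, and the parameters with a periodic orbit are dense. The second one is a non-linear version of Masur's theorem on periodic directions of translation surfaces.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{generalized interval exchange transformation} (GIET) cuts an interval into finitely many pieces, deforms each piece by an increasing diffeomorphism, and puts the pieces back in another order. These maps describe the holonomy of orientable foliations on surfaces, as circle diffeomorphisms do on the torus.

Most of their theory concerns \emph{irrational} GIETs, which are semi-conjugated to minimal standard interval exchange transformations (IETs). S.~Marmi, P.~Moussa and J.-C.~Yoccoz showed that such maps can have wandering intervals for almost every combinatorial rotation number in higher genus \cite{MMY10}, and they described local smooth conjugacy classes \cite{MMY12}. Rigidity theorems were obtained by K.~Cunha and D.~Smania \cite{CS}, S.~Ghazouani and C.~Ulcigrai \cite{GU}, P.~Berk and F.~Trujillo \cite{BT}, and N.~Goncharuk, I.~Gorbovickis and M.~Yampolsky \cite{GGY1,GGY2}. In this article we ask how often a GIET is irrational, and what the other maps look like.

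On the circle the answer is classical. In smooth monotone families of diffeomorphisms, irrational rotation numbers occupy a set of parameters of positive measure, by results of V.~Arnold and M.~Herman \cite{He}. Singularities change this. The set has measure zero for critical circle maps, by a theorem of G.~\'Swi\k{a}tek \cite{Sw}, and for maps with a break, by a theorem of K.~Khanin and E.~Vul \cite{KV}. Maps with several breaks were studied by D.~Khmelev \cite{Kh}. These proofs rest on a priori bounds valid for every rotation number, which are false in higher genus.

Beyond this, the known results concern mainly affine maps and the associated dilation surfaces. I.~Liousse \cite{Li} proved that Morse--Smale behaviour is topologically generic for transversely affine foliations. Full measure was obtained by A.~Boulanger, C.~Fougeron and S.~Ghazouani \cite{BFG} for one explicit family in genus two, and by Ghazouani \cite{Gh} for piecewise affine circle maps with two breaks. Boulanger, Ghazouani and G.~Tahar \cite{BGT} extended to dilation surfaces the theorem of H.~Masur \cite{Ma} on the density of directions with a closed leaf.

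\subsection{Typicality in parameter space}
In the rigidity theorems above, `typical' refers to a measure on the set of combinatorial rotation numbers. Here it refers to the Lebesgue measure on the parameters of a family of maps. Among the open problems of \cite[Section 1.2]{MMY12} is the question of whether, in a generic smooth family of GIETs, the rotation number is irrational with positive probability. Berk and Trujillo \cite[Section 1.1]{BT} record the expectation that it is not, and single out the relation between the two notions of typicality as a question of independent interest.

We confirm this expectation. Notice that we cannot impose any arithmetic condition along the way, since we do not know in advance how rotation numbers are distributed in a family.

\subsection{Description of results}
A one-parameter family is \emph{monotone} if increasing the parameter pushes all orbits to the right (Definition \ref{def:mono}). The model is $f+t \bmod 1$. Our main result, Theorem \ref{thm:main}, says that in every monotone family almost every map is either Morse--Smale, or minimal with zero mean non-linearity. It follows that, once the shapes of the branches are fixed and the mean non-linearity is not zero, almost every choice of lengths gives a Morse--Smale map (Corollary \ref{cor:profile}). It also follows that almost every member of a generic family is Morse--Smale (Corollary \ref{cor:generic}). There is no restriction on the combinatorics and no smallness assumption.

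Two intermediate results make no assumption on the mean non-linearity. Theorem \ref{thm:denjoy} says that Denjoy's theorem, although false for GIETs, holds for almost every parameter. Theorem \ref{thm:closing} says that periodic orbits occur for a dense set of parameters.

The second alternative of Theorem \ref{thm:main} cannot be removed. It has positive measure for circle diffeomorphisms, and full measure for the families of IETs obtained by turning the direction on a translation surface. We do not decide whether it is negligible, in higher genus, for families that are generic \emph{within} the hypersurface of zero mean non-linearity. This hypersurface contains the return maps of smooth foliations with Morse singularities.

The main tool is a replacement for a priori bounds (Proposition \ref{prop:limit}). We fix a small interval and choose the parameter at random. We then show that the first return maps can degenerate in only one way: some branches disappear, in the domain and in the image at the same time. Zooming in on phase space and parameter space together produces a new family of GIETs. At a density point of the minimal parameters, this family has no hyperbolic periodic orbit. But it has a periodic orbit by Theorem \ref{thm:closing}, and its branches are all strictly convex or all strictly concave if the mean non-linearity is not zero. These facts are incompatible.

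Several ideas come from earlier work. The use of density points, and of convexity to open intervals of parameters with periodic orbits, follows the circle case \cite{Sw,KV}. The estimates for parameters close to a connection are in the spirit of \cite{KMS,MW}. The induction on complexity in Theorem \ref{thm:closing} is modelled on J.~Smillie's proof of Masur's theorem \cite{Sm}.

\subsection{Outline of the article}
Section \ref{sc:prelim} contains the definitions and some elementary lemmas. The results are stated in Section \ref{sc:results}. They are proved in Section \ref{sc:proofs} assuming three propositions, whose proofs occupy Sections \ref{sc:limit} and \ref{sc:convex}.

\section{Preliminaries}\label{sc:prelim}

\subsection{Notations}
GIETs act on $(0,1)$, and their branches extend to $C^1$ diffeomorphisms between closed intervals. We use the following notations.

\begin{center}
\renewcommand{\arraystretch}{1.25}
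\begin{tabular}{|>{\scshape\footnotesize}l|p{0.66\textwidth}|}\hline
Combinatorics & an irreducible permutation $\pi$ on an alphabet $\A$ of $d\ge2$ letters\\\hline
Branches & $f_\alpha:I_\alpha\to f(I_\alpha)$, $\alpha\in\A$, with $I_\alpha$ open\\\hline
Singular points & the set $S$ of endpoints of the $I_\alpha$ other than $0,1$\\\hline
Singular values & the set $V$ of endpoints of the $f(I_\alpha)$ other than $0,1$\\\hline
Connection & a relation $f^n(v)=u$ with $v\in V$, $u\in S$, $n\ge0$\\\hline
Itineraries & for $w=\alpha_0\dots\alpha_{n-1}$, $f_w=f_{\alpha_{n-1}}\circ\dots\circ f_{\alpha_0}$, and $I_w$ is the interval of points with itinerary $w$\\\hline
Space of GIETs & $\mathcal X^r_\pi=\Sigma\times\Sigma\times\mathrm{Diff}^r_+([0,1])^\A$, with $\Sigma\subset\R^\A$ the open unit simplex\\\hline
Mean non-linearity & $\NL(f)=\sum_\alpha\int_{I_\alpha}D\log Df$\\\hline
\end{tabular}
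\end{center}

A point $(\lambda,\lambda',\varphi)\in\mathcal X_\pi^r$ lists the lengths of the $I_\alpha$, the lengths of their images, and the affinely rescaled branches. We call $\varphi$ the \emph{profile}. The number $\NL(f)$ depends only on $\varphi$.

We leave $f$ undefined on $S$, so orbits may be finite. The map also acts bijectively on one-sided points $x^+$ and $x^-$, and \emph{one-sided orbits} are always infinite. A \emph{wandering interval} is an open interval whose forward iterates are all defined, are pairwise disjoint, and do not converge to a periodic orbit.

A GIET is \emph{minimal} if it has no connection and all its infinite forward and backward orbits are dense. It is \emph{Morse--Smale} if it has no connection, it has finitely many periodic orbits, all hyperbolic, and every infinite forward or backward orbit converges to one of them. Irrational GIETs have no periodic orbit, so they are never Morse--Smale.

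\subsection{Monotone families}

\begin{definition}\label{def:mono}
Let $P$ be a compact interval. A family $(f_t)_{t\in P}$ of GIETs with a fixed permutation is \emph{monotone} if its branches extend to maps $f_\alpha:\R\times P\to\R$ and the following holds.
\begin{itemize}
\item[(M1)] The functions $\log Df_\alpha$ are bounded and Lipschitz on $\R\times P$, and
\[C^{-1}(s-t)\le f_\alpha(x,s)-f_\alpha(x,t)\le C(s-t)\qquad\text{for }t<s.\]
\item[(M2)] Singular points are non-increasing and singular values are non-decreasing functions of $t$. A given singular point and a given singular value coincide for at most one $t$.
\end{itemize}
\end{definition}

Singular points and values are then Lipschitz in $t$. By induction on the length of $w$, as long as $I_w$ is not empty, its endpoints are continuous and non-increasing in $t$, and those of $f_w(I_w)$ are non-decreasing. The class of monotone families is invariant under the \emph{inversion} $f_t\mapsto f_{-t}^{-1}$ and the \emph{reflection} $f_t(x)\mapsto1-f_{-t}(1-x)$.

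Our results are local in $t$. It is therefore enough to check (M1) near the closure of each $I_\alpha$: one extends the branch by making its derivative equal to $1$ outside a slightly larger interval. We have two examples in mind, both starting from a GIET $f$ of class $C^2$.
\begin{itemize}
\item[(a)] The family $f+t\bmod1$ is monotone near all but finitely many $t\in[0,1]$.
\item[(b)] Keep the profile of $f$, and replace each $u\in S$ by $u-t$ and each $v\in V$ by $v+t$. This is a segment in $\Sigma\times\Sigma$ whose direction depends only on $\pi$. The $t$-derivative of a branch could vanish on $\overline{I_\alpha}$ only if that branch fixed $0$ or $1$, which irreducibility forbids. So the family is locally monotone.
\end{itemize}

From now on a monotone family is fixed, and $E\subset P$ denotes the Borel set of parameters for which $f_t$ is minimal. The letters $c,C$ and the symbol $\asymp$ refer to positive constants depending on the family and on the quantities indicated. Estimates for $\partial_s$ are estimates for difference quotients.

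\begin{lemma}\label{lem:onesided}
If $t$ is interior to $P$ and $f_t$ has a periodic one-sided orbit, then $f_s$ has a periodic orbit for some $s$ arbitrarily close to $t$.
\end{lemma}
\begin{proof}
Let $w$ be the itinerary of one period, and let $l(s)$ be the left endpoint of $I_w$. If $f_t$ has no periodic orbit, we may assume by reflection that $f_w(l(t),t)=l(t)$. The functions $f_w(l(s),s)$ and $-l(s)$ are non-decreasing. They cannot both be constant on an interval, because $f_w$ is strictly increasing in $s$. So their sum changes sign at $t$. Fix $y\in I_w$ and choose $s$ near $t$ so that $f_w(\cdot,s)-\mathrm{id}$ has opposite signs at $l(s)$ and at $y$.
\end{proof}

\subsection{Distortion estimates}
For an orbit segment $x_0,\dots,x_n$ of $f_t$, possibly one-sided, we write
\[D_j=Df_t^j(x_0),\qquad M=\sum_{j=0}^nD_j,\qquad L=\sum_{j=0}^nD_j^{-1}.\]
We call $L$ the \emph{length} of the segment.

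\begin{lemma}\label{lem:dist}
Let $w$ be the itinerary of such a segment, $n\ge1$, and let $w_j$ be its prefix with $j$ letters. In the region $\delta:=|x-x_0|+|s-t|L\le c/M$ we have
\[|f_{w_j}(x,s)-x_j|\le CD_j\delta,\qquad \tfrac12D_j\le Df_{w_j}(x,s)\le2D_j,\qquad\partial_sf_w\asymp D_nL.\]
Moreover, $\log Df_w$ is $CM$-Lipschitz in $x$ and $CML$-Lipschitz in $s$.
\end{lemma}
\begin{proof}
Let $e_j=|f_{w_j}(x,s)-x_j|$. By (M1), $e_{j+1}\le e^{Ce_j}e_jD_{j+1}/D_j+C|s-t|$. Hence $e_j\le CD_j\delta\exp(C\sum_{i<j}e_i)$. If $c$ is small, induction gives the first estimate. The second follows because $\sum_je_j+n|s-t|\le CM\delta$, as $n\le ML$. The remaining ones follow from the chain rule.
\end{proof}

Suppose that $f_t^n$ is defined on an open interval $U$ and that $\sum_{j=0}^n|f_t^jU|\le A$. Then the maps $f_t^j|_U$ have distortion at most $e^{CA}$. We define the \emph{response}
\[R(U,n)=\sum_{j=0}^n|f_t^jU|^{-1}.\]
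With constants depending on $A$, the orbits starting in $\overline U$ satisfy $M\le C/|U|$ and $L\asymp|U|R(U,n)$. The next lemma says that, when the parameter increases, orbits near the left side of the intervals $f_t^jU$ slide into them. Singular points on that side are no obstruction.

\begin{lemma}[Sliding]\label{lem:slide}
Let $U$ be as above, $n\geq 1$ and $R=R(U,n)$. Let $x$ belong to the left half of $\overline U$ and let $t<s\le t+c/R$. Then the $f_s$-orbit of $x^+$ has the itinerary of $U$ up to time $n$, and for $1\le j\le n$,
\[f_s^j(x)\in f_t^jU,\qquad Df_s^j(x)\asymp\frac{|f_t^jU|}{|U|},\qquad\partial_sf_s^n(x)\asymp R\,|f_t^nU|.\]
The constants depend on $A$.
\end{lemma}
\begin{proof}
Let $w$ be the itinerary of $U$. Since $ML\le CR$, Lemma \ref{lem:dist} gives the derivative estimates and
\[0<f_{w_j}(x,s)-f_{w_j}(x,t)\le Cc\,|f_t^jU|.\]
The left endpoints of the intervals $I_\alpha$ do not move to the right. Their right endpoints move by at most $C(s-t)\le Cc|f_t^jU|$. The distance from $f_{w_j}(x,t)$ to the right endpoint of $f_t^jU$ is comparable to $|f_t^jU|$. So the itinerary is preserved if $c$ is small.
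\end{proof}

The lemma applies to a singular value $x=v(s)$ if $v(t)$ is the left endpoint of $U$, because $0\le v(s)-v(t)\le Cc|U|$. We shall also use its three symmetric versions. For instance, backward orbits near the right side slide in when $s$ increases.

An \emph{obstacle} is a singular point, or one of finitely many points marked in advance and independent of $t$. We say that $n\geq1$ is a \emph{near miss} of an open interval $W$ for $f_t$ if $W,\dots,f_t^nW$ are disjoint and $W$ can be extended to the right to an interval $U$ such that
\begin{itemize}
\item $|U|\le(1+c_1)|W|$ and $U,\dots,f_t^nU$ contain no obstacle,
\item the right endpoint of $f_t^nU$ is an obstacle.
\end{itemize}
The constant $c_1>0$ is fixed by the following lemma.

\begin{lemma}\label{lem:miss}
Let $c_1$ be small enough. For every near miss $n$ there is $\epsilon\asymp1/R(W,n)$ with the following property. If $s\in[t+\epsilon/2,t+\epsilon]$, then the $f_s$-orbit of some point of $W$ passes through the intervals $f_t^jU$, $j<n$, and lands on the obstacle at time $n$.
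\end{lemma}
\begin{proof}
By Lemma \ref{lem:dist}, $|f_t^jU|\le2|f_t^jW|$. So Lemma \ref{lem:slide} applies, with $A=2$, to the backward orbit of the obstacle. Put $\epsilon=c/R(U,n)$. For the given $s$, the $n$-th preimage of the obstacle lies in $U$, at a distance at least $c'|U|$ from its right endpoint. The constant $c'$ does not depend on $c_1$, and we take $c_1<c'$.
\end{proof}

\subsection{Sets with many holes}
Let $B$ be a subset of an interval $\Delta$, and let $r_i=2^{-i}|\Delta|$ for $i\ge0$. We say that $B$ has a \emph{hole at scale $i$} near $t$ if $[t-r_i,t+r_i]$ contains an open interval of length $r_i/4$ disjoint from $B$.

\begin{lemma}\label{lem:holes}
If $B$ has holes at $m$ scales or more near each of its points, then its outer measure is at most $480|\Delta|/m$.
\end{lemma}
\begin{proof}
Let $B_i$ be the closed set of points of $\overline B$ with a hole at scale $i$. Let $N_i$ be the set of points whose distance to $B$ lies in $[r_i/16,r_i]$. For $t\in B_i$, the set $N_i\cap[t-r_i,t+r_i]$ has measure at least $r_i/8$. Taking a maximal $2r_i$-separated subset of $B_i$, we get $|B_i|\le32|N_i|$. The sets $N_i$ lie in an interval of length $3|\Delta|$ and overlap at most five times. So $\sum_i|B_i|\le480|\Delta|$, and Markov's inequality concludes.
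\end{proof}

\subsection{Partial exchanges}
Limits of GIETs need not be bijective. A \emph{partial exchange} is an injective map $F$ from a finite union of disjoint open subintervals of $(0,1)$ into $(0,1)$, continuous and increasing on each of them. It comes with a finite set $S\subset(0,1)$, disjoint from the domain and containing all endpoints of these intervals other than $0,1$. It also comes with a similar set $V$ for the range. We say that $F$ has \emph{no connection} if no orbit goes from $V$ to $S$ and no branch fixes $0^+$ or $1^-$.

The next lemma consists of classical arguments (compare \cite{dMvS}). In it, equalities of sets are understood up to finite sets.

\begin{lemma}\label{lem:top}
Let $F$ be a partial exchange with no connection.
\begin{enumerate}
\item Every periodic one-sided orbit is a periodic orbit.
\item If $F$ is defined on a finite union of open intervals $Y$ and $F(Y)=Y$, then every boundary point of $\overline Y$ in $(0,1)$ is periodic.
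\item If $F$ has a wandering interval, then it has one, $H=(a,b)$, with the following properties. Every letter in its itinerary occurs infinitely often. There are $p_i\to\infty$ and $b_i\downarrow b$ such that $F^{p_i}$ is defined on $(a,b_i]$ and sends $b_i$ to the right endpoint of the branch domain containing $F^{p_i}H$.
\item Suppose that $F$ has no wandering interval. Let $H$ be a finite union of intervals whose forward images are pairwise disjoint. Then $H$ is a finite union of intervals, each of which eventually leaves the domain or converges to a periodic orbit.
\item Suppose that $F$ has no periodic point and that $F^{\pm1}$ have no wandering interval. Then either $F$ has no infinite forward orbit, or its domain and range are cofinite and it is minimal.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A periodic one-sided orbit through $S\cup\{0,1\}$ passes through both $S$ and $V$, so it contains a connection.

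(2) Let $x$ be such a boundary point. Then so is $F(x)$ unless $x\in S$, and so is $F^{-1}(x)$ unless $x\in V$. There are finitely many boundary points and no connection.

(3) Call \emph{homterval} an open interval on which all iterates of $F$ are defined. Let $H_n$ be the maximal homterval containing the $n$-th image of a wandering interval. If $H_n=H_{n+q}$, then the orbits of $F^q$ in $H_n$ converge monotonically to one-sided periodic points. By (1), this contradicts the definition of wandering interval. So the $H_n$ are disjoint.

For large $n$, the closure of $H_n$ therefore lies in the domain of a branch, and $F(H_n)=H_{n+1}$ by maximality. Take $H=H_n$ with $n$ large. The orbit of $b$ is infinite, but no interval $(a,b+r)$ is a homterval. The first time at which its image is not contained in the domain tends to infinity as $r\to0$. This gives $p_i$ and $b_i$.

(4) Each point of $S$ belongs to at most one image of $H$. Cut $H$ at the corresponding preimages.

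(5) Let $H$ be the interior of the complement of the domain. By (4) for $F^{-1}$, the set $\bigcup_{n\ge0}F^{-n}H$ is a finite union of intervals. Let $Y$ be the interior of its complement. Then $F(Y)\subset Y$. The set $Y\setminus F(Y)$ has disjoint images which never leave the domain, so $F(Y)=Y$ by (4). By (2), $Y$ is empty or cofinite. In the first case all but finitely many points leave the domain, and there is no infinite forward orbit.

In the second case the domain and the range are cofinite. Let $U$ be an open interval. Only finitely many points of $U$ reach $V\cup\partial U$ under $F^{-1}$ before returning to $U$. Each complementary interval returns to $U$, since otherwise it would wander. So $\bigcup_{n\ge0}F^{-n}U$ is a finite union of intervals. As before it is invariant, hence cofinite, and every infinite forward orbit meets $U$. The same argument applies to $F^{-1}$.
\end{proof}

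\subsection{First return maps}
Let $J$ be an open interval with $\overline J\subset(0,1)$, and take its endpoints as marked points. A \emph{cut} of $f_t$ is a point of $J$ which reaches an obstacle before returning to $J$. Each of the $d+1$ obstacles produces at most one cut. Cuts of $f_t^{-1}$ are defined in the same way.

For all but countably many $t\in E$ there are exactly $d+1$ cuts of each kind, and the first return map to $J$ has $d+2$ branches. The images of the domain of a branch before its return are the \emph{floors} of a \emph{tower}. The floors are disjoint and cover $(0,1)$ up to a finite set. In particular, the rescaled branches $\psi$ satisfy $\mathrm{Lip}(\log D\psi)\le C$.

\begin{definition}
Let $\Delta\subset P$ be an interval. The pair $(J,\Delta)$ is a \emph{$K$-box} if, for all $t\in\Delta$, the following holds for both $f_t$ and $f_t^{-1}$. There is no singular point in $\overline J$, and every non-trivial orbit segment from $\overline J$ to $\overline J$ or to a singular point has length
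\[L\ge\frac{|J|}{K|\Delta|}.\]
\end{definition}

Thus $\Delta$ is long enough for every cut to move across a definite part of $J$. We do not ask the combinatorics of the return map to be constant on $\Delta$.

\section{Statements of the results}\label{sc:results}

\begin{theorem}[Typical dynamics]\label{thm:main}
Let $(f_t)_{t\in P}$ be a monotone family of GIETs. For Lebesgue almost every $t\in P$, either $f_t$ is Morse--Smale, or $f_t$ is minimal and $\NL(f_t)=0$.
\end{theorem}

\begin{corollary}\label{cor:profile}
Let $\pi$ be irreducible and let $\varphi$ be a profile of class $C^2$ with non-zero mean non-linearity. Then $(\lambda,\lambda',\varphi)$ is Morse--Smale for almost every $(\lambda,\lambda')\in\Sigma\times\Sigma$. Moreover, for every GIET $f$ with this profile, $f+t\bmod1$ is Morse--Smale for almost every $t$.
\end{corollary}

\begin{corollary}[Generic families]\label{cor:generic}
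Let $2\le r\le\infty$, $0\le l\le\infty$ and $k\ge1$. For a residual set of families in $C^l([0,1]^k,\mathcal X^r_\pi)$, the Morse--Smale parameters form an open set of full Lebesgue measure. In particular, the irrational parameters have measure zero.
\end{corollary}

Theorem \ref{thm:main} relies on the next two results.

\begin{theorem}[Denjoy property]\label{thm:denjoy}
In a monotone family, for almost every $t$, the maps $f_t^{\pm1}$ have no wandering interval and $f_t$ is either Morse--Smale or minimal.
\end{theorem}

\begin{theorem}[Periodic orbits]\label{thm:closing}
In a monotone family, the parameters for which $f_t$ has a periodic orbit are dense.
\end{theorem}

\section{Proof of the main results}\label{sc:proofs}

We first state three propositions, which are proved in Sections \ref{sc:limit} and \ref{sc:convex}. Return maps are always rescaled to $(0,1)$.

\begin{proposition}[Limit families]\label{prop:limit}
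Let $E'\subset E$ be a Borel set, and let $(J_k,\Delta_k)$ be $K$-boxes with $|E'\cap\Delta_k|/|\Delta_k|\to1$. After passing to a subsequence, there are $t_k\in E'$, $\epsilon_k>0$ and a family of GIETs $(F_s)_{|s|\le s_0}$ with a fixed permutation such that the following holds.
\begin{enumerate}
\item The interval $[t_k-s_0\epsilon_k,t_k+s_0\epsilon_k]$ lies in $\Delta_k$, and the density of $E'$ in it tends to $1$.
\item Each branch of $F_s$, with its domain, is the limit of a branch of the return map of $f_{t_k+s\epsilon_k}$ to $J_k$ whose itinerary does not depend on $s$. The extended branches converge in $C^1$ near the closure of the domain, uniformly in $s$.
\item The map $F_0$ is minimal.
\item The family satisfies \textup{(M1)} and \textup{(M2)}, except that some branches may be independent of $s$. There is $m$ such that every one-sided orbit segment of $F_s$ with $m$ steps uses a branch that depends on $s$.
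\end{enumerate}
\end{proposition}

Given a limit family, consider the $d-1$ cuts of $f_{t_k}$ in $J_k$ produced by singular points. Their limits are singular points of $F_0$, which we call \emph{essential}. Let $e\le d-1$ be their number.

\begin{proposition}[Reduction]\label{prop:reduce}
A limit family has the following properties.
\begin{enumerate}
\item There is a monotone family $(G_s)$ on at most $e+1$ intervals such that, if some $G_s$ has a periodic orbit, then so does some $F_s$ with $|s|<s_0$.
\item If $e=d-1$, there are $c>0$ and intervals $J_k'\subset J_k$ with $|J'_k|\ge\frac9{10}|J_k|$ such that, for large $k$, all branches of the return map of $f_{t_k}$ to $J_k'$ have domain and image longer than $c|J_k|$. The endpoints of $J'_k$ have distinct bi-infinite orbits.
\end{enumerate}
\end{proposition}

\begin{proposition}[Convexity]\label{prop:convex}
Suppose that $\{t\in E:\NL(f_t)>0\}$ has positive measure. Then there is a limit family such that $DF_s$ is strictly increasing on each branch, for every $s$.
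\end{proposition}

\subsection{Proof of Theorem \ref{thm:main}}
By Theorem \ref{thm:denjoy}, it suffices to show that $\NL(f_t)=0$ for almost every $t\in E$. Suppose not. The reflection changes the sign of $\NL$, so we may apply Proposition \ref{prop:convex}. By Proposition \ref{prop:reduce}(1) and Theorem \ref{thm:closing}, some $F_s$ with $|s|<s_0$ has a periodic point $x$. Let $q\ge m$ be a multiple of its period.

The map $F_s^q$ is strictly convex near $x$, so there is a nearby point $y$ with $F_s^q(y)\ne y$. It is also strictly increasing in $s$. Hence there is a non-trivial compact interval of values of $s$ for which $F_s^q-\mathrm{id}$ is defined on $[x,y]$ and has opposite signs at $x$ and $y$. For all these $s$ and all large $k$, the map $f_{t_k+s\epsilon_k}$ has a periodic point, by Proposition \ref{prop:limit}(2). This contradicts Proposition \ref{prop:limit}(1). \qed

\subsection{Proof of Corollaries \ref{cor:profile} and \ref{cor:generic}}
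We first check that Morse--Smale maps form an open set. Let $f$ be one. Choose small trapping neighbourhoods $A$ of its attracting orbits and $A'$ of those of $f^{-1}$.

Call \emph{chain} a sequence with $x_j\in\overline{I_{\alpha_j}}$ and $x_{j+1}=f_{\alpha_j}(x_j)$. Since there is no connection, every infinite chain is eventually an orbit, and so it meets $A\cup A'$. By compactness, there is $n$ such that all orbit segments with $n$ steps of all maps near $f$ meet $A\cup A'$. For these maps the sets $A$ and $A'$ remain trapping, with the same hyperbolic dynamics, and the singular values still enter $A$. So these maps are Morse--Smale.

Corollary \ref{cor:profile} now follows from Theorem \ref{thm:main}, applied to examples (a) and (b), and from Fubini's theorem.

For Corollary \ref{cor:generic}, the families whose Morse--Smale parameters have measure larger than $1-1/n$ form an open set. To see that it is dense, take any family. Post-compose one component of its profile with a fixed smooth diffeomorphism close to the identity, of mean non-linearity $\sigma$. This adds $\sigma$ to $\NL$. For all but countably many $\sigma$, almost every member of the new family has $\NL\neq0$. Now move all members by the same small $t$ along the segments of example (b). By Theorem \ref{thm:main} and Fubini's theorem, for almost every $t$, almost every member becomes Morse--Smale. \qed

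\subsection{Proof of Theorem \ref{thm:denjoy}}
By monotonicity, each itinerary gives a connection for finitely many parameters at most. So only countably many parameters have a connection.

For a word $w$, the equation $f_w(x,t)=x$ defines $t$ as a Lipschitz function of $x$. Its derivative vanishes wherever $Df_w=1$, and the image of the set of such points is null. So, for almost every $t$, all periodic orbits are hyperbolic.

Suppose that $f_t$ has a wandering interval and no connection. By Lemma \ref{lem:top}(3), there is an interval $W$ with rational endpoints on which all iterates of $f_t$ are defined and which has infinitely many near misses. Let $B_W$ be the set of parameters for which $W$ has these two properties. Since $R(W,n)\ge n$, Lemma \ref{lem:miss} gives holes in $B_W$ at infinitely many scales near each of its points. So $B_W$ is null by Lemma \ref{lem:holes}. The same argument applies to the inverse family.

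Let $f=f_t$ avoid all these null sets. If it has no periodic point, it is minimal by Lemma \ref{lem:top}(5). Assume that it has one.

There are finitely many periodic orbits. Indeed, let $w$ be the itinerary of one of them. The fixed points of $f_w$ in $\overline{I_w}$ are interior and hyperbolic, hence finite in number. Let $x$ be the largest. The part of $I_w$ to the right of $x$ converges to the orbit of $x$ under $f$ or under $f^{-1}$. One of its iterates ends at the right endpoint of some $I_\alpha$. The letter $\alpha$ and the direction of time determine $w$ up to a cyclic permutation.

Let $A,A'$ be trapping neighbourhoods as above, each a finite union of intervals. By Lemma \ref{lem:top}(4), the set $A\setminus f(A)$ splits into finitely many intervals which converge to repelling orbits under $f^{-1}$. Their iterates are disjoint, so they shrink and end up in $A'$. Likewise, $A'\setminus f^{-1}(A')$ ends up in $A$. Therefore
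\[Y=\bigcup_{n\ge0}\big(f^{-n}A\cup f^nA'\big)\]
is, up to a finite set, an invariant finite union of intervals. All periodic points are interior to it, so it is cofinite by Lemma \ref{lem:top}(2). Thus every infinite non-periodic forward orbit meets $Y$ and then enters $A$. The same holds for backward orbits and $A'$. Hence $f$ is Morse--Smale. \qed

\subsection{Proof of Theorem \ref{thm:closing}}
Since we may shrink $P$, it suffices to find one periodic orbit. Suppose that there is a monotone family with none, and choose it with $d$ minimal. By Theorem \ref{thm:denjoy}, $E$ has full measure. So Proposition \ref{prop:limit} applies to every sequence of $K$-boxes.

The limit family has no periodic point for $|s|<s_0$. Otherwise some $F^q_s(x)-x$ would change sign as a function of $s$, and the original family would have a periodic point. By Proposition \ref{prop:reduce}(1) and the choice of $d$, we get $e=d-1$. Thus
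\begin{equation}\label{eq:balanced}
\text{every sequence of $K$-boxes has a subsequence as in Proposition \ref{prop:reduce}(2).}
\end{equation}
We shall contradict this near a parameter with a connection.

Such a parameter exists in the interior of $P$. Otherwise the itinerary of a singular value $v$ would be constant there. For interior parameters $t<s$ with $t\in E$, we would have $f_s^n(v(s))\ge f_t^n(v(t))+c(s-t)$ for all $n\ge1$. By (M2), the $f_t$-orbit of $v(t)$ would then avoid an interval to the left of each singular point, contrary to minimality.

Let $t_*$ be an interior parameter with a connection starting at $v$. By Lemma \ref{lem:onesided}, the orbit of $v^+$ is not periodic, so it meets $S$ finitely many times. Hence, after $n_0\ge1$ steps, it reaches a singular value $v'\ne v$ whose forward orbit $(x_j)_{j\ge0}$ is infinite. Put
\[D_j=Df_{t_*}^j(x_0),\qquad L_n=\sum_{j=0}^nD_j^{-1}.\]

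\subsubsection*{Case 1: $L_n\to\infty$}
Fix $n\geq1$, and let $\epsilon$ be very small depending on $n$. For $t_*<t\le t_*+\epsilon$, the orbit of $v(t)$ follows that of $v^+$, by Lemma \ref{lem:slide}. By Lemma \ref{lem:dist}, the points $y=f_t^{n_0+n}(v(t))$ and $y'=f_t^n(v'(t))$ satisfy
\[|y-y'|\le C_1D_n\epsilon,\qquad|y'-x_n|\le C_1D_nL_n\epsilon,\]
with $C_1$ independent of $n$. Let $J$ be the interval of radius $4C_1D_nL_n\epsilon$ around $x_n$, and let $\Delta=[t_*,t_*+\epsilon]$.

Backward orbits from $\overline J$ follow $x_n,\dots,x_0$, so they reach length $D_nL_n/2$ before they stop or return. If $\epsilon$ is small, so do forward orbits, because $\sum_jD_j^{-1}=\infty$. Thus $(J,\Delta)$ is a $K$-box with $K$ independent of $n$.

The distinct points $y,y'$ lie in the middle half of $J$, and they are the first entries of $v(t),v'(t)$ into $J$. So the return map to any interval $J'$ as in Proposition \ref{prop:reduce}(2) has a branch whose image is shorter than $|J|/L_n$. Letting $n\to\infty$, we contradict \eqref{eq:balanced}.

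\subsubsection*{Case 2: $L_n$ is bounded}
Discard the first point of the orbit, so that $x_0\notin V$, and let $\Lambda=\sum_{j\geq0}D_j^{-1}$. Let
\[J=(x_0-r,x_0+r),\qquad\Delta=[t_*,t_*+\theta r],\]
where $\theta<1$ is a small constant times $1/\Lambda$. All lengths are at least $1$, so for small $r$ this is a $(2/\theta)$-box. By \eqref{eq:balanced}, along a sequence $r\to0$ we find $t\in E\cap\Delta$ and $J'\subset J$ as in Proposition \ref{prop:reduce}(2). We consider the towers of $f_t$ over $J'$. The constants below do not depend on $r$.

\emph{Adjacent floors have comparable lengths.} Let $z$ be their common endpoint. The claim is clear if $z\in J'$. Otherwise, one of the two half-orbits of $z$ is infinite and avoids $\partial J'$ at non-zero times; we take the forward one if $z\in\partial J'$. The two floors travel side by side along this half-orbit until it enters $J'$. There they are both images, or both domains, of branches. The claim follows by bounded distortion.

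Let $\delta>0$ be small, and choose $j_0$ with $\sum_{j\ge j_0}D_j^{-1}\le\delta$. For small $r$, Lemma \ref{lem:dist} gives $|f_t^{-j_0}(x_{j_0})-x_0|\le C\Lambda\theta r\le r/2$. So $x_{j_0}$ lies in the closure of a floor of length at least $c\,rD_{j_0}$, where $c$ does not depend on $\delta$.

Suppose, more generally, that $x_i\in\overline{U_i}$, where $i\ge j_0$ and $U_i$ is a floor with $|U_i|\ge\gamma rD_i$. We say that the orbit \emph{follows the tower} as long as it uses the same letters as $U_i$ and $x_j\in\overline{U_j}$, where $U_j=f_t^{j-i}U_i$. If $\delta$ is small in terms of $\gamma$, then during this time
\begin{equation}\label{eq:follow}
|U_j|\ge\frac{\gamma rD_j}{C_2}\ge\frac{\gamma r}{C_2\delta}.
\end{equation}
Indeed, if this holds up to time $j$, then $t-t_*\le|U_l|$ for $i\le l\le j$. The logarithms of $|U_{l+1}|/|U_l|$ and $D_{l+1}/D_l$ then differ by at most $C|U_l|$, and $\sum_l|U_l|\le1$. Moreover, $0\le f_t(x_l)-x_{l+1}\le Cr$. So the points $f_t^{-(j-i)}(x_j)\in\overline{U_i}$ move to the left, by a total of at most
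\begin{equation}\label{eq:drift}
Cr|U_i|\sum_j|U_j|^{-1}\le C\gamma^{-1}\delta\,|U_i|.
\end{equation}

The last floor of a tower has length at most $Cr$. By \eqref{eq:follow}, the orbit starting at $x_{j_0}$ cannot reach it. So it follows its tower up to some time $j$ and no further. There are two ways in which this can happen.
\begin{itemize}
\item The point $x_j$ uses the same letter as $U_j$, but $x_{j+1}$ lies to the left of $f_tU_j$, within a distance $Cr$. Let $U'$ be the floor adjacent to $f_tU_j$ on the left.
\item The point $x_j$ uses another letter. By (M2), $u(t)\le x_j<u(t_*)$ for some singular point $u$. As $U_j$ and its neighbours are much longer than $r$, the left endpoint of $U_j$ is $u(t)$. Let $U'$ be the image of the floor adjacent to $U_j$ on the left. By (M2) again, $x_{j+1}$ is not to the right of $U'$.
\end{itemize}
In both cases $|U'|\asymp|U_j|$, and $x_{j+1}$ lies in $\overline{U'}$ within a distance $Cr$ from its right endpoint. We apply \eqref{eq:follow} and \eqref{eq:drift} to $U'$, with a new $\gamma$ which is still independent of $\delta$. If $\delta$ is small, the orbit stays at a distance much larger than $r$ from the left endpoints of the floors. So it never leaves the new tower, and it never reaches its last floor. This contradiction finishes the proof. \qed

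\section{Existence of limit families}\label{sc:limit}

\subsection{Proof of Proposition \ref{prop:limit}}
Let $\Phi_{k,t}$ be the rescaled return map of $f_t$ to $J_k$. Removing a countable set from $E'$, we may assume that it has $d+2$ branches for all $t\in E'\cap\Delta_k$.

Choose $t_k$ at random, uniformly in $E'\cap\Delta_k$. Record its relative position in $\Delta_k$, the endpoints of the domains and images of the branches of $\Phi_{k,t_k}$, and the profile. These data lie in a compact metric space, if profiles carry the $C^1$ topology. By passing to a subsequence and using Skorokhod's representation theorem, we may assume that they converge almost surely.

In the limit, we call a branch \emph{regular} if its domain and image are both non-degenerate, and \emph{flat} if only its domain is. The regular branches form a random partial exchange $F$. Its sets $S$ and $V$ consist of the limits in $(0,1)$ of the cuts of $f_{t_k}$ and $f_{t_k}^{-1}$, respectively.

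\begin{lemma}\label{lem:as}
Almost surely, no cut tends to $0$ or $1$, the map $F$ has no connection and no periodic point, and $F^{\pm1}$ have no wandering interval.
\end{lemma}

\begin{proof}
We use the following consequence of Lemma \ref{lem:holes} and Fatou's lemma. If each set $B_k\subset\Delta_k$ has holes at $N$ scales near each of its points, then
\begin{equation}\label{eq:fatou}
\mathbb P\big(t_k\in B_k\text{ for all large }k\big)\le C/N.
\end{equation}
We write $\Phi_t$ for $\Phi_{k,t}$ and use the rescaled coordinate on $J_k$.

\emph{Connections.} Fix $p\ge0$, $\eta>0$, $\zeta>0$, an obstacle of $f_t^{-1}$ and an obstacle of $f_t$. Let $y(t)$ and $z(t)$ be the cuts that they produce. Let $B_k$ be the set of $t\in E'\cap\Delta_k$ such that
\begin{itemize}
\item $(y,y+\eta)$ lies in the image of a branch of $\Phi_t$, and $(z-\eta,z)$ lies in the domain of a branch,
\item $\Phi_t^p$ is defined on $[y,y+\eta]$, with derivative between $\eta$ and $1/\eta$,
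\item $|\Phi_t^p(y)-z|\le\zeta$.
\end{itemize}
For $t\in B_k$ we have three sequences of iterates of intervals. The first carries $(y,y+\eta)$ back to its obstacle, the second carries it through $p$ returns, and the third carries $(z-\eta,z)$ forward to its obstacle. Let $R_-,R_0,R_+$ be their responses, with $R_0=0$ if $p=0$, and let $R$ be the sum. By the definition of a box, $R\ge c/|\Delta_k|$. Here and below the constants depend on $p,\eta,K$.

We apply Lemma \ref{lem:slide} to the three sequences. For $t<s\le t+c/R$, the three orbit segments stay inside the corresponding intervals, so they visit $J_k$ at the same times as before. Moreover,
\[\partial_sy\asymp R_-,\qquad\partial_s\Phi^p_s\asymp R_0,\qquad-\partial_sz\asymp R_+.\]
Thus $\Phi_s^p(y(s))-z(s)$ grows at a rate comparable to $R$, and $B_k$ does not meet $(t+C\zeta/R,\,t+c/R)$. This gives holes at $\log_2(1/\zeta)-C$ scales.

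Suppose now that an orbit of $F$ goes from $V$ to $S$. Take the rightmost cut of $f_{t_k}^{-1}$ converging to its first point, and the leftmost cut of $f_{t_k}$ converging to its last point. Then there are $p$ and a rational $\eta$ such that, for every $\zeta$ and all large $k$, the parameter $t_k$ belongs to one of the $(d+1)^2$ corresponding sets $B_k$. The union of these sets has relative measure at most $C/\log(1/\zeta)$ for small $\zeta$. So this event has probability zero, as in \eqref{eq:fatou}.

The same argument works with $p=0$ and with $z$ replaced by the constant $0$, or $y$ by the constant $1$. Together with the reflection, it shows that no cut tends to $0$ or $1$. Consequently, if a branch of $F$ fixed $0^+$ or $1^-$, so would a branch of $\Phi_{t_k}$ for large $k$. This is impossible for $t_k\in E$. Hence $F$ has no connection.

\emph{Periodic points.} Fix $p\geq1$, $\eta$, $\zeta$ and a closed interval $W$ with rational endpoints. Let $B_k$ be the set of $t\in E'\cap\Delta_k$ such that $\Phi_t^p$ is defined on the $\eta$-neighbourhood of $W$, with derivative between $\eta$ and $1/\eta$, and $\min_W|\Phi_t^p-\mathrm{id}|\le\zeta$.

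For $t\in B_k$, the function $\Phi_t^p-\mathrm{id}$ has a constant sign on $W$, say positive. Let $R\ge c/|\Delta_k|$ be the response of $W$ over $p$ returns. By Lemma \ref{lem:slide}, $\Phi_s^p-\mathrm{id}>\zeta$ on $W$ for $s\in(t+C\zeta/R,\,t+c/R)$. If the sign is negative we decrease $s$ instead. We obtain holes at $\log_2(1/\zeta)-C$ scales. By \eqref{eq:fatou}, almost surely $F$ has no periodic point.

\emph{Wandering intervals.} Fix an open interval $W$ with rational endpoints and integers $N,q$. Let $B_k(W,N,q)$ be the set of $t\in\Delta_k$ with the following two properties.
\begin{itemize}
\item The map $\Phi_t^q$ is defined on $W$.
\item Before its $q$-th return, $W$ has $N$ near misses. The corresponding numbers $\epsilon$ of Lemma \ref{lem:miss} are at most $|\Delta_k|$ and differ pairwise by a factor of $2$ at least.
\end{itemize}
For the parameters $s$ given by Lemma \ref{lem:miss}, the map $\Phi_s^q$ is not defined on all of $W$. So $B_k(W,N,q)$ has holes at $N$ scales near each of its points. By \eqref{eq:fatou} and Fatou's lemma in $q$, the following event has probability zero:
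\begin{equation}\label{eq:event}
\text{for every $N$, for all large $q$, for all large $k$,}\quad t_k\in B_k(W,N,q).
\end{equation}

Suppose that $F$ has a wandering interval. Take $H=(a,b)$ and $p_i$ from Lemma \ref{lem:top}(3). Choose $W$ with $\overline W\subset H$ and $b-\sup W<c_1|W|/2$. For each large $i$ and all large $k$, the interval $W$ has a near miss $n_{i,k}$ for $f_{t_k}$ between its returns number $p_i$ and $p_i+1$.

Let $\beta_0\beta_1\dots$ be the itinerary of $H$ under $F$. Let $L_{\beta,k}$ be the length of a return segment in the branch $\beta$, and let $L_k$ be the largest of these lengths among the branches that occur. The $j$-th return contributes an amount comparable to $L_{\beta_j,k}/(|J_k||F^jW|)$ to the response. So, for large $k$,
\[c\min_\beta\sum_{j<p_i,\ \beta_j=\beta}\frac1{|F^jW|}\ \le\ \frac{|J_k|}{L_k}\,R(W,n_{i,k})\ \le\ C\sum_{j\le p_i}\frac1{|F^jW|},\]
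where the minimum is over the branches that occur. Both bounds are independent of $k$. The lower one tends to infinity with $i$, since each of these branches occurs infinitely often. Also $|J_k|/L_k\le K|\Delta_k|$. Choosing $N$ sufficiently sparse values of $i$, we see that \eqref{eq:event} holds.

Hence almost surely $F$ has no wandering interval. The same is true of $F^{-1}$, by inversion.
\end{proof}

\begin{lemma}\label{lem:bij}
Almost surely, $F$ is a minimal GIET.
\end{lemma}
\begin{proof}
Otherwise, by Lemmas \ref{lem:as} and \ref{lem:top}(5), $F$ has no infinite forward orbit. In particular there is a flat branch. The image of a flat branch is a point of $V$. Its orbit is finite and avoids $S$, so it ends in the open domain of a flat branch. Repeating this, we find a cycle of flat branches. For large $k$, an iterate of $\Phi_{k,t_k}$ then maps the domain of one of these branches continuously into a compact part of itself. So $f_{t_k}$ has a periodic point, although $t_k\in E$.
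\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
We must make sure that the branches which have disappeared do not come back when the parameter moves. Let $d_*$ be the largest number of branches that $F$ has with positive probability. For $\eta>0$, let $Z_k(\eta)$ be the set of $t\in\Delta_k$ such that $t\notin E'$, or more than $d_*$ domains or more than $d_*$ images of branches of $\Phi_{k,t}$ are longer than $\eta$.

By Lemma \ref{lem:bij}, $|Z_k(\eta)|/|\Delta_k|\to0$ for every $\eta$. So the same holds for $Z_k=Z_k(\eta_k)$, for some sequence $\eta_k\to0$. By the Hardy--Littlewood inequality, the maximal function of the indicator of $Z_k$, evaluated at $t_k$, tends to zero in probability. Along a subsequence it does so almost surely.

We now fix an outcome for which this convergence holds, the conclusions of Lemmas \ref{lem:as} and \ref{lem:bij} hold, $F$ has $d_*$ branches, and the relative position of $t_k$ in $\Delta_k$ has an interior limit. For each regular branch $\beta$, let $L_{\beta,k}$ be the length of one of its return segments. Put
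\[\epsilon_k=\frac{|J_k|}{\max_\beta L_{\beta,k}}\le K|\Delta_k|.\]
For small $s_0$, the interval $[t_k-s_0\epsilon_k,t_k+s_0\epsilon_k]$ lies in $\Delta_k$, and the density of $Z_k$ in it tends to zero. This proves (1).

Let $w$ be the itinerary of the branch $\beta$ at $t_k$. Its orbits satisfy $M\le C/|J_k|$, where $C$ now depends on $F$. So Lemma \ref{lem:dist} applies to the rescaling of $f_w(\cdot,t_k+s\epsilon_k)$, for $|s|\le s_0$, on a fixed neighbourhood of the closed domain of $\beta$. Along a subsequence, these maps converge to a map $F_\beta(x,s)$ such that $\log DF_\beta$ is Lipschitz and
\[\partial_sF_\beta\asymp\lim_k\frac{L_{\beta,k}\,\epsilon_k}{|J_k|}\in[0,1].\]
The limit on the right equals $1$ for some $\beta$.

Consider the set of points that keep the itinerary $w$ and the same positions relative to $\partial J_k$. It is the domain of a branch of $\Phi_{k,t_k+s\epsilon_k}$. Its endpoints are maxima or minima of preimages of obstacles. So they are non-increasing in $s$, and uniformly Lipschitz by Lemma \ref{lem:dist}. Likewise, the endpoints of its image are non-decreasing and uniformly Lipschitz. We pass to a subsequence along which all endpoints converge uniformly.

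For every $s$, the $d_*$ limit domains fill $(0,1)$ up to a finite set. Otherwise they would leave a gap for a whole interval of values of $s$. For parameters in $E'$, the gap would contain one more domain of definite length. All the corresponding parameters would then lie in $Z_k$, which is impossible. The same holds for the images. So we obtain a family of GIETs $F_s$ with $F_0=F$. This proves (2), (3) and, for small $s_0$, the first part of (4).

Finally, every infinite chain of $F_0$ is eventually a dense orbit. By compactness, there is $m$ such that every chain with $m$ steps passes through the open domain of a branch that depends on $s$. This persists for small $s$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:reduce}}
We identify $J_k$ with $(0,1)$. The singular points of $F_0$ have infinite, dense and pairwise disjoint backward orbits. Finite pieces of these orbits are limits of the corresponding pieces for $\Phi_{k,t_k}$.

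We begin with (2). Choose $J'\subset(0,1)$ of length at least $9/10$ whose endpoints have distinct bi-infinite orbits for $F_0$ and for every $f_{t_k}$. The cuts of $f_{t_k}$ in $J'$ converge to the first backward entries into $J'$ of the essential points and of the two endpoints. If $e=d-1$, these $d+1$ limits are distinct. So all domains have definite length. Each of them contains an interval on which the return map converges to a composition of branches of $F_0$. So all images have definite length too.

We turn to (1). Fix an essential point $z$. For large $N$, choose consecutive points $a<b$ of the set $\{F_0^{-j}(z):0\le j\le N\}$, very close to a point with a bi-infinite orbit. We may assume that the return times to $[a,b]$ exceed $m$, and that the singular values of $F_0$ need more than $m$ steps to reach $[a,b]$. Let $a(s),b(s)$ be the corresponding preimages of the continuation $z(s)$ under $F_s$. Let $\widetilde F_s$ be the return map of $F_s$ to $(a(s),b(s))$.

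The cuts of this map are the first backward entries of the singular points of $F_s$. The endpoints add no further cut, because they lie on the backward orbit of $z(s)$ before its first entry. Since $F_0$ is minimal, the itineraries of the branches are constant for small $s$.

Let $y$ be a cut produced by a singular point of $F_0$ that is not essential. The cuts of $f_{t_k}$ in $(a,b)$ can accumulate only on backward orbits of essential points, hence not on $y$. So, for large $k$, the two branches of $\widetilde F_0$ adjacent to $y$ correspond to the same itinerary $w$ of $f_{t_k}$. For all small $s$, these two branches of $\widetilde F_s$ are therefore restrictions of one map, the limit of the rescaled $f_w$. We erase all such cuts. At most $e+1$ branches remain, and the permutation is irreducible by minimality.

The family $\widetilde F_s$ satisfies (M1), because return times exceed $m$. Its singular points and values satisfy (M2). It remains to fix the endpoints $a(s),b(s)$, which are non-increasing. Let $\chi_a,\chi_b$ be smooth functions with values in $[0,1]$, equal to $1$ near $a$ and $b$ respectively. We take their supports small and away from the singular points and values. Put
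\[h_s(x)=x+(a(s)-a)\chi_a(x)+(b(s)-b)\chi_b(x),\qquad G_s=h_s^{-1}\circ\widetilde F_s\circ h_s.\]

The point $\widetilde F_s(a(s)^+)$ is the image of a singular value of $F_s$ after more than $m$ steps. So it increases at a rate at least $c>0$. Since $D\widetilde F_s$ is Lipschitz in $(x,s)$ and $a(s)$ is non-increasing, we get $\partial_s(\widetilde F_s\circ h_s)\ge c/2$ on the support of $\chi_a$, if this support is small. The same holds near $b$. Also, $h_s^{-1}$ is non-decreasing in $s$. So, for small $s$, the maps $G_s$ form a monotone family on $(a,b)$.

A periodic orbit of $G_s$ gives a periodic one-sided orbit of $F_s$. By Proposition \ref{prop:limit}(4), the proof of Lemma \ref{lem:onesided} applies to the family $(F_s)$. It gives a periodic orbit for a nearby parameter. \qed

\section{Convexity of limit families}\label{sc:convex}

This section contains the proof of Proposition \ref{prop:convex}. We do not know that $f_t$ is ergodic for the Lebesgue measure, so we work with conditional expectations.

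\subsection{Equidistribution of the non-linearity}
Let $\nu_t=D\log Df_t$, computed branch by branch. Let $\kappa_t$ be its conditional expectation, for the Lebesgue measure, with respect to the $f_t$-invariant sets. Both functions are uniformly bounded, and $\int\kappa_t=\NL(f_t)$.

The map $t\mapsto(\nu_t,\kappa_t)\in L^2\times L^2$ is Borel. Indeed, $\nu_t$ is weakly continuous in $t$. The operators $Q_tg=g\circ f_t-g$ and their adjoints are strongly continuous in $t$, and $\kappa_t=\lim_n\exp(-nQ_t^*Q_t)\nu_t$. By Lusin's theorem, there is a compact set $E'\subset\{t\in E:\NL(f_t)>0\}$ of positive measure on which this map is continuous. Let $t_*\in E'$ be a density point of $E'$.

\begin{lemma}\label{lem:equi}
Let $\tau_k\in E'$ tend to $t_*$. Let $T_k$ be a disjoint union of intervals $f_{\tau_k}^jW_k$, $0\le j<n_k$, with $|W_k|+|f_{\tau_k}^{n_k}W_k|\to0$. Then $\int_{T_k}(\nu_{\tau_k}-\kappa_{\tau_k})\to0$.
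\end{lemma}
\begin{proof}
Let $\phi$ be a weak limit in $L^2$ of the indicators of the sets $T_k$. For continuous $g$,
\[\int_{T_k}g=\int_{T_k}(g\circ f_{\tau_k})\,Df_{\tau_k}+o(1).\]
Passing to the limit, we see that $\phi$ is $f_{t_*}$-invariant. Along the corresponding subsequence, the integrals in the statement tend to $\int\phi\,(\nu_{t_*}-\kappa_{t_*})=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:convex}}
Choose $\kappa>0$ such that the invariant set $Y=\{\kappa_{t_*}>2\kappa\}$ has positive measure. Consider the towers of $f_{t_*}$ over a sequence of intervals shrinking to a point with a bi-infinite orbit. The floors shrink uniformly, since their endpoints eventually include any given finite part of the backward orbit of a singular point.

At each stage, one of the at most $d+2$ towers contains a proportion $1/(d+2)$ of $Y$ or more. By the Lebesgue density theorem, $Y$ has density $1-o(1)$ in one of its floors. By invariance and bounded distortion, the same is true in all of its floors $U_0,\dots,U_{h}$. Their total length is bounded below, so $h\to\infty$.

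Let $R=\sum_j|U_j|^{-1}$. Consecutive floors have comparable lengths. So there is $0<i<h$ such that the sums over $j\le i$ and over $j\ge i$ are both comparable to $R$. At the $k$-th stage, let $J_k$ be the middle third of $U_i$ and let
\[\Delta_k=[t_*-c/R,\ t_*+c/R].\]
By Lemma \ref{lem:slide}, for $t\in\Delta_k$ and $0\le j\le h$,
\begin{equation}\label{eq:inside}
f_t^{j-i}(\overline{J_k})\subset U_j,\qquad Df_t^{j-i}\asymp|U_j|/|U_i|\ \text{ on }\overline{J_k}.
\end{equation}
Hence the pairs $(J_k,\Delta_k)$ are $K$-boxes for a fixed $K$. The intervals $\Delta_k$ shrink to the density point $t_*$, so Proposition \ref{prop:limit} gives a limit family $(F_s)$.

Fix $s$, and fix $x<y$ in the domain of a branch of $F_s$. By Proposition \ref{prop:limit}(1), there are $s_k\to s$ such that $\tau_k=t_k+s_k\epsilon_k\in E'\cap\Delta_k$. Let $W_k\subset J_k$ be the interval corresponding to $(x,y)$. Let $T_k$ be the union of its images under $f_{\tau_k}$ before the return to $J_k$. By the chain rule and Lemma \ref{lem:equi},
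\begin{equation}\label{eq:chain}
\log\frac{DF_s(y)}{DF_s(x)}=\lim_k\int_{T_k}\nu_{\tau_k}=\lim_k\int_{T_k}\kappa_{\tau_k}.
\end{equation}

Both $W_k$ and its image under the return map occupy a definite proportion of $J_k$. By \eqref{eq:inside}, the set $T_k$ occupies a definite proportion of every floor $U_j$. So $\liminf_k|T_k|>0$.

Since $\kappa_{\tau_k}\to\kappa_{t_*}$ in $L^2$, we have $\kappa_{\tau_k}>\kappa$ on $\bigcup_jU_j$ outside a set of measure $o(1)$. The function $\kappa_{\tau_k}$ is $f_{\tau_k}$-invariant. By \eqref{eq:inside}, it exceeds $\kappa$ on a proportion $1-o(1)$ of $J_k$. By bounded distortion, it does so on a proportion $1-o(1)$ of $T_k$. As $\kappa_{\tau_k}$ is uniformly bounded, the limit in \eqref{eq:chain} is positive. \qed

\begin{thebibliography}{99}

\bibitem{BT} P.~Berk and F.~Trujillo, \emph{Rigidity for piecewise smooth circle homeomorphisms and certain GIETs}, Adv. Math. (2024).

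\bibitem{BFG} A.~Boulanger, C.~Fougeron and S.~Ghazouani, \emph{Cascades in the dynamics of affine interval exchange maps}, Ergodic Theory Dynam. Systems 40 (2020).

\bibitem{BGT} A.~Boulanger, S.~Ghazouani and G.~Tahar, \emph{Closed geodesics in dilation surfaces}, arXiv preprint (2021).

\bibitem{CS} K.~Cunha and D.~Smania, \emph{Rigidity for piecewise smooth homeomorphisms on the circle}, Adv. Math. 250 (2014).

\bibitem{Gh} S.~Ghazouani, \emph{Teichm\"uller dynamics, dilation tori and piecewise affine circle homeomorphisms}, Comm. Math. Phys. 383 (2021).

\bibitem{GU} S.~Ghazouani and C.~Ulcigrai, \emph{A priori bounds for GIETs, affine shadows and rigidity of foliations in genus two}, Publ. Math. IH\'ES 138 (2023).

\bibitem{GGY1} N.~Goncharuk, I.~Gorbovickis and M.~Yampolsky, \emph{Hyperbolicity of renormalization for maps with multiple breaks}, arXiv:2609.14848.

\bibitem{GGY2} N.~Goncharuk, I.~Gorbovickis and M.~Yampolsky, \emph{Renormalization and rigidity of analytic non-linear interval exchange transformations}, arXiv:2609.14851.

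\bibitem{He} M.~Herman, \emph{Mesure de Lebesgue et nombre de rotation}, Lecture Notes in Math. 597, Springer, 1977.

\bibitem{KMS} S.~Kerckhoff, H.~Masur and J.~Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. 124 (1986).

\bibitem{KV} K.~Khanin and E.~Vul, \emph{Circle homeomorphisms with weak discontinuities}, Adv. Soviet Math. 3 (1991), 57--98.

\bibitem{Kh} D.~Khmelev, \emph{Rational rotation numbers for homeomorphisms with several break-type singularities}, Ergodic Theory Dynam. Systems 25 (2005).

\bibitem{Li} I.~Liousse, \emph{Dynamique g\'en\'erique des feuilletages transversalement affines des surfaces}, Bull. Soc. Math. France 123 (1995).

\bibitem{MMY10} S.~Marmi, P.~Moussa and J.-C.~Yoccoz, \emph{Affine interval exchange maps with a wandering interval}, Proc. London Math. Soc. 100 (2010).

\bibitem{MMY12} S.~Marmi, P.~Moussa and J.-C.~Yoccoz, \emph{Linearization of generalized interval exchange maps}, Ann. of Math. 176 (2012).

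\bibitem{Ma} H.~Masur, \emph{Closed trajectories for quadratic differentials with an application to billiards}, Duke Math. J. 53 (1986).

\bibitem{dMvS} W.~de Melo and S.~van Strien, \emph{One-dimensional dynamics}, Springer, 1993.

\bibitem{MW} Y.~Minsky and B.~Weiss, \emph{Nondivergence of horocyclic flows on moduli space}, J. Reine Angew. Math. 552 (2002).

\bibitem{Sm} J.~Smillie, \emph{The dynamics of billiard flows in rational polygons}, Encyclopaedia Math. Sci. 100, Springer, 2000.

\bibitem{Sw} G.~\'Swi\k{a}tek, \emph{Rational rotation numbers for maps of the circle}, Comm. Math. Phys. 119 (1988).

\end{thebibliography}
\end{document}
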